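\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Fil}{\operatorname{Fil}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Uniform Sobolev inequalities of arbitrary order]{Uniform Sobolev inequalities for differential operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
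\subjclass[2020]{35B45, 42B15, 42B20, 35B60}
\keywords{Sobolev inequality, uniform estimate, higher order operator, Hodge norm}

\begin{abstract}
We extend the uniform Sobolev inequality of Kenig, Ruiz, and Sogge from second order operators to operators of any order $2\le m<d$ on $\R^d$. Let $P$ be a real or complex form of degree $m$ with nonzero discriminant. We prove that $\|u\|_q\le C\|(P(D)+R(D))u\|_p$, with one constant $C$ for all complex polynomials $R$ of degree less than $m$, whenever $1/p-1/q=m/d$, $p<\frac{2d-m}d$ and $q>\frac{2d-m}{d-m}$. Restricted weak type bounds hold at the two endpoints. Neither ellipticity nor curvature is assumed. The hypothesis on $P$ cannot be dropped, since the inequality fails for the bilaplacian. Carleman estimates and unique continuation theorems for $L^{d/m}$ potentials follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a form, that is, a homogeneous polynomial with complex coefficients, of degree $m\ge2$ in $d\ge2$ variables. We call $P$ \emph{nonsingular} if
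\[
\nabla P(\zeta)\ne0\quad\text{for all }\zeta\in\C^d\setminus\{0\}.
\]
Equivalently, the discriminant of $P$ is not zero. Thus a generic form is nonsingular, and a quadratic form is nonsingular exactly when it is non-degenerate. We study the operators
\[
F(D)=P(D)+R(D),\qquad D=-i\nabla,
\]
where $R$ is any complex polynomial of degree less than $m$. The question is whether
\begin{equation}\label{Sob}
\|u\|_{L^q(\R^d)}\le C\|F(D)u\|_{L^p(\R^d)},\qquad u\in W^{m,p}(\R^d),
\end{equation}
holds with $C$ independent of $R$. Homogeneity forces
\begin{equation}\label{gap}
\frac1p-\frac1q=\frac md .
\end{equation}

For real non-degenerate quadratic forms the answer is complete. Kenig, Ruiz, and Sogge \cite{KRS} found the optimal range of $p,q$ when $P$ is elliptic, and proved \eqref{Sob} with $q=p'$ when it is not. Jeong, Kwon, and Lee \cite{JKL} showed that the optimal range in the non-elliptic case is given by \eqref{gap} together with $p<2(d-1)/d$ and $q>2(d-1)/(d-2)$. These inequalities contain both uniform resolvent estimates and Carleman estimates, which accounts for their use in spectral theory and unique continuation.

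For $m\ge3$ the results known to us concern special lower order terms. Sikora, Yan, and Yao \cite{SYY} treated constant $R$ for real elliptic $P$ whose level surfaces have nonvanishing Gaussian curvature. Carleman estimates with linear weights, which correspond to $F(\xi)=P(\xi+iv)$, are known for the powers of the Laplacian \cite{KU,JKL2}. Wang \cite{Wa} obtained $L^p$ Carleman estimates for certain classes of elliptic operators.

Two features of the second order problem are lost in higher order. The real part of $R$ can no longer be reduced to a constant by a translation, and it produces characteristic surfaces with degenerate and singular points which move with $R$. Also, the imaginary part of $R$ is no longer affine, so it cannot be frozen by a Littlewood--Paley decomposition in one direction. These obstacles are discussed, for evolution equations, in \cite{HHZ}. Our main theorem shows that \eqref{Sob} survives both.

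\begin{thm}\label{main}
Let $2\le m<d$ and let $P$ be a nonsingular form of degree $m$, with real or complex coefficients. Suppose that $p,q$ satisfy \eqref{gap} and
\begin{equation}\label{range}
p<\frac{2d-m}{d},\qquad q>\frac{2d-m}{d-m}.
\end{equation}
Then \eqref{Sob} holds for every complex polynomial $R$ of degree less than $m$, with $C$ depending only on $P$ and $p$. If $(1/p,1/q)$ is one of the endpoints
\[
B=\Big(\frac d{2d-m},\frac{(d-m)^2}{d(2d-m)}\Big),\qquad
B'=\Big(1-\frac{(d-m)^2}{d(2d-m)},\frac{d-m}{2d-m}\Big),
\]
then $\|u\|_{q,\infty}\le C\|F(D)u\|_{p,1}$ for $u\in\cS(\R^d)$, again uniformly in $R$.
\end{thm}

The range always contains the dual pair $(p,q)=(\frac{2d}{d+m},\frac{2d}{d-m})$. For $m=2$ and real non-elliptic $P$ the theorem reduces to the estimates of \cite[Theorem 1.1]{JKL}, so \eqref{range} is optimal there. For complex quadratic forms it appears to be new.

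\begin{rem}
We do not determine the optimal range for $m\ge3$. For particular $P$ the range can exceed \eqref{range}, as it does for the Laplacian.
\end{rem}

\begin{rem}
It is not enough to require $\nabla P\ne0$ at real points. The form $|\xi|^4$ is elliptic and has spheres as level sets, but \eqref{Sob} fails for it (Section \ref{nec}).
\end{rem}

\noindent\textit{Dispersive estimate.} Let $E_F(t)$ be the Fourier multiplier operator with symbol
\[
e^{itF(\xi)}\,\mathbf 1_{\{t\im F(\xi)>0\}} .
\]
Up to sign, it is the tempered fundamental solution of $\partial_t-iF(D)$, and integration in $t$ yields $F(D)^{-1}$. Its symbol jumps across the hypersurface $\im F=0$, on which we have no control. Nevertheless it decays at the rate predicted by scaling.

\begin{thm}\label{disp}
Let $d,m\ge2$ and let $P$ be a real nonsingular form of degree $m$. There is a constant $C=C(P)$ such that, for all complex $R$ of degree less than $m$ and all $t\neq 0$,
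\[
\|e^{it(\re F)(D)}\|_{L^1\to L^\infty}+\|E_F(t)\|_{L^1\to L^\infty}\le C|t|^{-d/m}.
\]
\end{thm}

Earlier estimates for $e^{itF(D)}$ with real $F$ use non-degeneracy of the Hessian (see \cite{KPV,KAY}) or low dimension \cite{BKS}. Uniform bounds for degenerate oscillatory integrals, a problem going back to Arnold (see \cite{AGV}), were obtained by Karpushkin \cite{Ka} in two variables and by Gressman \cite{Gre} for a class of cubic phases. The exponent $d/m$ agrees with the lower bound for the minimal exponent of $F$ which follows from the work of Musta\c t\u a and Popa \cite{MP}. Cluckers and Nguyen \cite{CN} conjectured the corresponding bound for exponential sums.

\medskip
\noindent\textit{Oscillatory integrals and periods.} Both theorems rest on an estimate for $\int e^{iF}d\xi$ (Theorem \ref{osc}) which has two additional features. It gains a power when $F$ is far from a translate of $P$, and this gain is what allows the jump in $E_F(t)$. It also tracks the constant as $P$ approaches a singular form, which is needed for complex $P$.

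After adding variables, the integral becomes the Fourier transform of a period of a pencil of projective hypersurfaces whose top Hodge piece is a line. Minus the logarithm of the Hodge norm on this line is subharmonic on the whole pencil, and its total Riesz mass is determined by $P$. Jensen's formula then controls the period, however the critical values of $F$ cluster. The link between oscillatory integrals and periods is due to Malgrange and Varchenko (see \cite{AGV}). The hypersurfaces we use are known as hypersurfaces of Calabi--Yau type, and their degenerations are studied by other methods in \cite{Pa}.

From dispersion we pass to \eqref{Sob} by the Keel--Tao theorem \cite{KT} and a dyadic summation modelled on \cite{JKL}. The deduction of resolvent bounds from Strichartz estimates is a known device (see \cite{BM}), and \eqref{range} is the range suggested by the inhomogeneous estimates of \cite{Fo,Vi}.

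\medskip
Section 2 contains the facts about periods and the subharmonicity statement. Section 3 proves the oscillatory integral estimate. Theorems \ref{disp} and \ref{main} are proved in Section 4, and Section 5 gives the applications.

\medskip
\noindent\textit{Notations.} The letters $C,A$ stand for large constants and $\e$ for a small positive one. We write $X\lesssim Y$ for $X\le CY$. Forms have degree $m$ unless stated otherwise. The \emph{leading form} of a polynomial $F$ of degree $m$ is its homogeneous part of degree $m$, and $|F|$ is the Euclidean norm of its coefficients. Real and imaginary parts of polynomials are taken coefficientwise. The open disc with center $z$ and radius $r$ is $\DD(z,r)$.

\section{Preliminaries}

\subsection{Polynomials and oscillatory integrals}\label{poly}
The singular forms in a given number of variables are the zeros of an irreducible homogeneous polynomial $\delta$, the discriminant. It satisfies $\delta(P\circ g)=\delta(P)$ when $\det g=1$ (see \cite{GKZ}). We normalize it so that $|\delta(P)|\le|P|^{\deg\delta}$. The ideal generated by the first derivatives of a polynomial $F$ is denoted by $J_F$.

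If $P$ is nonsingular, $\partial_1P,\dots,\partial_dP$ is a regular sequence. So all relations among these forms are generated by the trivial ones, whose coefficients have degree $m-1$. Let $F$ have leading form $P$. Then $\C[\xi]/J_F$ has dimension $(m-1)^d$, and the critical points of $F$ depend continuously on $F$. Moreover,
\begin{equation}\label{Hbasis}
\text{each element of $J_F$ of degree less than $m$ equals $a\cdot\nabla F$ for some $a\in\C^d$.}
\end{equation}
Indeed, if the coefficients in $\sum g_j\partial_jF$ have positive maximal degree and the top terms cancel, subtracting trivial relations lowers that degree.

Let $F$ be a real polynomial on $\R^N$ whose leading form has no real critical point other than $0$. We set
\[
I(F)=\lim_{\e\to0}\int_{\R^N}e^{iF(\xi)}\chi_\e(\xi)\,d\xi .
\]
Here $\chi_\e$ is any family in $\cS(\R^N)$ which tends to $1$ locally uniformly and has uniformly bounded derivatives of each order. Integration by parts in the region $|\xi|\ge C(1+|F|)$ shows that the limit exists, does not depend on $\chi_\e$, and is smooth in $F$. It also shows that, for a fixed leading form, the derivatives of $I(F)$ in the lower coefficients are $O((1+|F|)^A)$. Affine changes of variables and iterated integration are permitted. We note that $I(\la y^m)=c_\pm|\la|^{-1/m}$ on $\R$ for $\pm\la>0$, with $c_\pm\ne0$.

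We use the word \emph{definable} for globally subanalytic sets and functions. This class contains the semialgebraic sets and is closed under projections and suprema, and its sets have finitely many connected components \cite{DM}. We need two further properties.
\begin{itemize}
\item[(D1)] A definable function of $s\in(0,1]$ is $O(s^{-A})$ as $s\to0$, for some $A$.
\item[(D2)] If $W(\sigma,r)>0$ is definable, there is a finite set of rational numbers such that, for each $\sigma$, $W(\sigma,r)$ is asymptotic to $c(\sigma)r^{a}$ as $r\to0$, with $c(\sigma)>0$ and $a$ in that set \cite[Proposition 5.2]{Mi}.
\end{itemize}

\subsection{Periods and the Hodge norm}\label{hodge}
In the rest of this section $m\ge3$, $k\ge2$ and
\[
n+1=km .
\]
Let $\cH$ be the space of forms in $x_0,\dots,x_n$, and let $\Sigma\subset\cH$ be the hypersurface of singular forms. For $G\in\cH$ put $U_G=\mathbb P^n(\C)\setminus\{G=0\}$. With $\Omega=\sum_j(-1)^jx_j\,dx_0\wedge\dots\wedge\widehat{dx_j}\wedge\dots\wedge dx_n$, the expression $\Omega/G^k$ is a holomorphic $n$-form on $U_G$. Let $\omega_G\in H^n(U_G,\C)$ be its class.

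Suppose that $G$ is real and $\nabla G\ne0$ on the unit sphere $S^n\subset\R^{n+1}$. Put $z_s(x)=x+is\nabla G(x)$. For small $s>0$ we have $\im G(z_s(x))>0$ on $S^n$, so $z_s$ defines a class $\gamma_G\in H_n(U_G)$. It is locally constant in $G$ and is unchanged when $G$ is multiplied by a positive number.

\begin{lem}\label{period}
For such $G$ we have $I(G)=\frac{i^k\Gamma(k)}m\int_{\gamma_G}\omega_G$.
\end{lem}

\begin{proof}
Take $\chi_\e(z)=\exp(-\e\sum z_j^2)$. On the cones $\{rz_s(x):r\ge0,\ x\in S^n\}$ with small $s\ge0$ we have $\im G\ge0$ and $\re\sum z_j^2\ge r^2/2$. By Stokes' theorem we may replace $\R^{n+1}$ by such a cone with $s>0$, and then let $\e\to0$. On the cone $dz_0\wedge\dots\wedge dz_n=r^n\,dr\wedge z_s^*\Omega$. Finally, $\int_0^\infty e^{ir^mw}r^n\,dr=i^k\Gamma(k)/(mw^k)$ for $\im w>0$.
\end{proof}

For $G\notin\Sigma$ the residue identifies $H^n(U_G,\C)$ with the primitive cohomology of degree $n-1$ of the hypersurface $G=0$. These spaces form a polarized variation of Hodge structure over $\cH\setminus\Sigma$. So there is a flat Hermitian form $S$ for which the Hodge components are orthogonal and definite, with alternating signs. Making all the signs positive gives the \emph{Hodge norm} $\|\cdot\|$. We give $H_n(U_G,\C)$ the dual norm, so that $|\int_\gamma\omega|\le\|\gamma\|\|\omega\|$. The following facts are classical.

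\begin{itemize}
\item[(H1)] (Griffiths \cite{Gr}; see \cite[Chapter 6]{Vo}.) For $1\le l\le n$ the classes of $Q\,\Omega/G^l$, with $Q$ homogeneous of degree $(l-k)m$, span the step $\Fil^{n-l}$ of the Hodge filtration. Such a class lies in $\Fil^{n-l+1}$ if and only if $Q\in J_G$. In particular $\Fil^{n-k+1}=0$, and $\Fil^{n-k}$ is the line spanned by $\omega_G\ne0$.
\item[(H2)] Given a holomorphic map $\DD(0,1)\to\cH\setminus\Sigma$, each nonzero flat section $\gamma$ of homology or cohomology satisfies
\[
\big|d\log\|\gamma\|\big|\le C(n,m)\frac{|dz|}{1-|z|^2}.
\]
This holds because period maps decrease distances \cite[\S3]{Sc} and $\log\|\gamma\|$ is Lipschitz on the period domain. On the punctured unit disc the bound becomes $C|dz|/(|z|\log(1/|z|))$.
\item[(H3)] (Regularity and monodromy theorems; see \cite{De} and \cite[\S4]{Sc}.) Near a normal crossing boundary divisor $z_1\cdots z_l=0$ of $\cH\setminus\Sigma$, the vector of periods of $\omega_G$ over a flat basis equals $z_1^{M_1}\cdots z_l^{M_l}f(z)$. Here the $M_j$ are commuting matrices with rational eigenvalues, and $f$ is meromorphic with poles only on the divisor.
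\end{itemize}
A linear change of coordinates preserves the Hodge norm and multiplies $\Omega$ by its determinant. Hence
\begin{equation}\label{GL}
\|\omega_{G\circ g}\|=|\det g|^{-1}\|\omega_G\|,\qquad g\in GL_{n+1}(\C).
\end{equation}
We measure the proximity of $G$ to $\Sigma$ by $L(G)=\log\big(2+|G|^{\deg\delta}/|\delta(G)|\big)$.

\begin{lem}\label{growth}
{\rm(i)} For every real $G\in\cH\setminus\Sigma$ we have $\|\gamma_G\|\le CL(G)^C$.

{\rm(ii)} There is a positive definable function $N$ on $\cH\setminus\Sigma$ such that
\[
C^{-1}L(G)^{-C}N(G)\le\|\omega_G\|\le CL(G)^CN(G).
\]
\end{lem}

\begin{proof}
By homogeneity we may assume $|G|=1$. By resolution of singularities there is a proper map $\pi:Y\to\cH$ from a smooth variety, which is an isomorphism over $\cH\setminus\Sigma$ and for which $\pi^{-1}\Sigma$ has normal crossings. Cover the compact set $\pi^{-1}\{|G|=1\}$ by finitely many coordinate polydiscs of radius $1/2$, such that the coordinates extend to radius $1$ and $\delta\circ\pi$ is a unit times a monomial in $z_1,\dots,z_l$, with positive exponents. Then $\log(1/|z_j|)\lesssim L$ for $j\le l$.

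Cover the complement of the divisor in each polydisc by finitely many sectors, by which we mean products of half-discs and discs. On a sector the local systems are trivial. Integrating (H2) in one coordinate at a time, we see that the norm of any fixed nonzero flat section on a sector lies between $C^{-1}L^{-C}$ and $CL^C$.

The real forms of norm one meet each sector in a definable set, which has finitely many components. On each component $\gamma_G$ is the restriction of one flat section. This proves (i).

For (ii), apply the same bounds to a flat basis and its dual basis. They show that, on a sector, $\|\omega_G\|$ is comparable to the length of the period vector up to powers of $L$. In (H3) we may replace the $M_j$ by their semisimple parts, again at the cost of powers of $L$. In a common eigenbasis the resulting length is comparable to $\max_i|f_i(z)|\prod_j|z_j|^{a_{ij}}$ with rational $a_{ij}$, and this is definable. Define $N$ by this expression, using the first sector which contains the point.
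\end{proof}

\subsection{Subharmonicity}
Away from $\Sigma$ the next statement is Griffiths' curvature formula. What matters for us is that it remains true across the singular members of a pencil.

\begin{prop}\label{subh}
Let $G_z=G^0+zG^1$, $G^1\ne0$, be a complex line in $\cH$ which is not contained in $\Sigma$. Then $\varphi(z)=-\log\|\omega_{G_z}\|$ extends to a subharmonic function on $\C$. If $G_z\notin\Sigma$, then $\Delta\varphi(z)>0$ if and only if $G^1\notin J_{G_z}$.
\end{prop}

\begin{proof}
Suppose $G_z\notin\Sigma$. The derivative $\omega'$ of $\omega=\omega_{G_z}$ is the class of $-kG^1\Omega/G_z^{k+1}$. By (H1), $\omega'=a\omega+\vartheta$, where $\vartheta$ lies in the next Hodge component and vanishes exactly when $G^1\in J_{G_z}$. Choose the sign of $S$ so that $S(\omega,\omega)=\|\omega\|^2$. Then $S(\vartheta,\vartheta)=-\|\vartheta\|^2$, and
\[
\partial\bar\partial\log S(\omega,\omega)
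=\frac{S(\omega',\omega')S(\omega,\omega)-|S(\omega',\omega)|^2}{S(\omega,\omega)^2}
=-\frac{\|\vartheta\|^2}{\|\omega\|^2}.
\]
It remains to show that $\varphi$ is bounded above near the finitely many $z$ with $G_z\in\Sigma$.

Let $\Sigma^*$ be the set of $G\in\Sigma\setminus\{0\}$ such that $\Omega/G^k$ has a nonzero period over some cycle in $U_G$. This set is open in $\Sigma$, since the same cycle can be used for nearby forms. To see that it is not empty, write $r^2=x_0^2+x_1^2+x_2^2$, and put $b=r^m$ for even $m$ and $b=x_0r^{m-1}$ for odd $m$. The form $G=b+\sum_{j\ge3}x_j^m$ is singular at $(0,1,i,0,\dots,0)$ and has no critical point on $S^n$. In polar coordinates,
\[
I(b)=\frac{4\pi}m\Gamma(3/m)e^{3\pi i/(2m)}\quad\text{or}\quad I(b)=\frac{4\pi}m\int_0^\infty s^{3/m-2}\sin s\,ds>0,
\]
respectively. So $I(G)\ne0$, and $G\in\Sigma^*$ by Lemma \ref{period}.

By generic topological triviality \cite[Corollaire 5.1]{Ve}, the spaces $U_G$ form a fibre bundle over a smooth, dense, Zariski open subset $\Sigma^\circ$ of $\Sigma$. It is connected because $\Sigma$ is irreducible. Locally on $\Sigma^\circ$ the group $H_n(U_G)$ is generated by finitely many fixed cycles, whose periods are holomorphic in $G$. Hence $\Sigma^\circ\setminus\Sigma^*$ is an analytic subset of $\Sigma^\circ$, and it is proper by the previous paragraph. It follows that $\Sigma\setminus\Sigma^*$ lies in a countable union of complex submanifolds of $\cH$ of codimension at least two. Its image in $\cH/\C G^1$ has measure zero. So, for almost every $G^0$, the line meets $\Sigma$ only in $\Sigma^*$.

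Consider such a line and a point $c$ with $G_c\in\Sigma^*$. There is a fixed cycle $\gamma$ for which $|\int_\gamma\omega_{G_z}|$ is bounded below near $c$. By (H2), $\|\gamma\|\lesssim\log^C(1/|z-c|)$, and therefore $\varphi(z)\le C\log\log(1/|z-c|)$ near $c$. Applying the maximum principle to $\varphi+\e\log|z-c|$ and letting $\e\to0$, we see that $\varphi$ is bounded above near $c$. So $\varphi$ is subharmonic on $\C$ for these lines.

For a general line, surround each singular point by a circle which avoids $\Sigma$. For almost every nearby parallel line, the values of $\varphi$ inside the circle are at most its maximum on the circle. Since $\|\omega_G\|$ is continuous on $\cH\setminus\Sigma$, this inequality passes to the limit.
\end{proof}

\begin{cor}\label{jensen}
Suppose in addition that the line meets $\Sigma$, and that $\|\omega_{G_z}\|=(\Lambda+o(1))|z|^{-\alpha}$ as $z\to\infty$, with $\Lambda>0$. Let $\rho(z)$ be the distance from $z$ to $\{c:G_c\in\Sigma\}$. Then the positive measure $\nu=\Delta\varphi/2\pi$ has total mass $\alpha$, and
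\[
\|\omega_{G_z}\|\le C(n,m,\alpha)\,\Lambda\,\rho(z)^{-\alpha}\exp\Big(-\int_{\rho(z)}^\infty\nu\big(\C\setminus\DD(z,s)\big)\frac{ds}s\Big).
\]
\end{cor}

\begin{proof}
Let $M(r)$ be the mean of $\varphi$ on $\partial\DD(z,r)$. Jensen's formula gives $M(r_1)-M(r)=\int_r^{r_1}\nu(\DD(z,s))\,ds/s$. Letting $r_1\to\infty$ we find that $\nu(\C)=\alpha$ and
\[
M(r)=\alpha\log r-\log\Lambda+\int_r^\infty\nu\big(\C\setminus\DD(z,s)\big)\frac{ds}s .
\]
Choose $\gamma\in H_n(U_{G_z},\C)$ of norm one with $\int_\gamma\omega_{G_z}=\|\omega_{G_z}\|$, and extend it as a flat section to $\DD(z,\rho(z))$. By (H2) its norm is at most $C$ on $\DD(z,\rho(z)/2)$. The function $\log|\int_\gamma\omega|$ is subharmonic, so $\log\|\omega_{G_z}\|\le C-M(\rho(z)/2)$.
\end{proof}

\section{Oscillatory integral estimate}

Let $F$ be a real polynomial on $\R^d$ with nonsingular leading form $P$. We call $F$ \emph{centered} if $F(0)=0$ and its part of degree $m-1$ is orthogonal to $\partial_1P,\dots,\partial_dP$. Translation by $a$ adds $a\cdot\nabla P$ to that part. Hence there is a unique $a\in\R^d$ such that
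\[
F^\circ(\xi)=F(\xi+a)-F(a)=P(\xi)+\sum_{1\le|\beta|<m}c_\beta\,\xi^\beta
\]
is centered. For fixed $P$, the vector $a$ depends linearly on $F-P$. We put
\[
[F]=\sum_\beta|c_\beta|^{m/(m-|\beta|)} .
\]
The polynomial $\la F(\la^{-1/m}\xi)$, $\la>0$, has the same leading form as $F$, and its bracket is $\la[F]$.

For $m\ge3$ fix $k\ge2$ with $n=km-1\ge2d$. Write $x=(\xi,\xi',y)\in\C^d\times\C^d\times\C^{n-2d}$. For any polynomial $F$ of degree at most $m$ in $d$ variables, set
\[
\mathbf F(x)=F(\xi)+F(\xi')+\sum_jy_j^m,\qquad G_{F,t}(x_0,x)=x_0^m\big(\mathbf F(x/x_0)-t\big).
\]
When $P$ is nonsingular, $G_{F,t}$ is singular exactly when $t$ is a complex critical value of $\mathbf F$. For a nonsingular complex form $P$ we define
\[
H(P)=\|\omega_{G_{P,1}}\|\quad\text{if }m\ge3,\qquad H(P)=|\det P|^{-1}\quad\text{if }m=2 .
\]
This function is continuous, and by \eqref{GL}
\begin{equation}\label{Hscale}
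H(P\circ g)=|\det g|^{-2}H(P),\qquad H(cP)=|c|^{-2d/m}H(P).
\end{equation}

\begin{thm}\label{osc}
Let $d,m\ge2$ and $\eta>0$. There are constants $C,\e>0$ such that
\[
|I(F)|^2\le C\,(1+H(P))\,|\delta(P)|^{-\eta}\,(1+[F])^{-\e}
\]
for every real polynomial $F$ whose leading form $P$ is nonsingular and satisfies $|P|\le1$.
\end{thm}

For $m=2$ we have $[F]=0$ and $|I(F)|^2=c\,H(P)$. So we assume $m\ge3$ in the proof. The reason for taking two copies of $F$ in $\mathbf F$ is the following lemma.

\begin{lem}\label{curv}
If $[F]\ne0$, there is a $t\in\C$ such that $G_{F,t}\notin\Sigma$ and $x_0^m\notin J_{G_{F,t}}$.
\end{lem}

\begin{proof}
Suppose not. Then for all large $t$ we can write $x_0^m=\sum_{j=0}^n\ell_j\,\partial_jG_{F,t}$ with linear forms $\ell_j$. Let $\mathcal A=\C[\xi]/J_F$, let $f$ be the class of $F$, and put $\mathbf f=f\otimes1+1\otimes f$. We set $x_0=1$, $y=0$ and read the identity in $\mathcal A\otimes\mathcal A$. There $\partial_jG_{F,t}=0$ for $j\ge1$, and $\partial_0G_{F,t}=m(\mathbf f-t)$ by Euler's identity. So
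\[
(\mathbf f-t)^{-1}=m\ell_0\in\mathcal E:=\mathcal A\otimes1+1\otimes\mathcal A .
\]
Expanding at $t=\infty$ we get $\mathbf f^2\in\mathcal E$, and hence $f\otimes f\in\mathcal E$. Since $(\mathcal A\otimes\mathcal A)/\mathcal E=(\mathcal A/\C)\otimes(\mathcal A/\C)$, the class $f$ is a constant $b$.

Now $m(F-b)-\xi\cdot\nabla F$ belongs to $J_F$ and has degree less than $m$. By \eqref{Hbasis}, $m(F-b)=(\xi-a)\cdot\nabla F$ for some $a\in\C^d$. This means that $F=P(\xi-a)+b$. The part of degree $m-1$ is $-a\cdot\nabla P$, so $a$ is real. Thus $F^\circ=P$, which contradicts $[F]\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{osc}}
For $0<\sigma\le1$, let $\cF_\sigma$ be the set of real centered $F$ with $[F]\le1$, $|P|\le1$ and $|\delta(P)|\ge\sigma$. It is compact. Let $\rho=\rho_F(t)$ be the distance from $t$ to the set of complex critical values of $\mathbf F$. In what follows, constants do not depend on $\sigma$ unless this is indicated.

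\subsubsection{Two general bounds}
As $t\to\infty$, the form $G_{F,t}(t^{-1/m}x_0,x)$ tends to $G_{P,1}$. By \eqref{GL}, Corollary \ref{jensen} applies to the line $t\mapsto G_{F,t}$ with $\alpha=1/m$ and $\Lambda=H(P)$. We denote its measure by $\nu_F$. Discarding the exponential factor, we obtain
\begin{equation}\label{nogain}
\|\omega_{G_{F,t}}\|\lesssim H(P)\,\rho^{-1/m}.
\end{equation}

Next, the set of pairs $(F,t)$ with $F\in\cF_s$ and $s\le\rho_F(t)\le1/s$ is compact. The maximum of $e^{L(G_{F,t})}$ over this set is a finite, monotone, definable function of $s$. By (D1),
\begin{equation}\label{Lbound}
L(G_{F,t})\lesssim\log\big(2+\sigma^{-1}+\rho+\rho^{-1}\big),\qquad F\in\cF_\sigma .
\end{equation}

\subsubsection{The gain when $[F]=1$}
Let $F_0\in\cF_\sigma$ and $[F_0]=1$. By Lemma \ref{curv} and Proposition \ref{subh}, the density of $\nu_{F_0}$ is positive at some non-critical $t$. This density is continuous in $(F,t)$ off the critical values. So it is bounded below on a fixed disc for all $F$ near $F_0$. By compactness there are $r_\sigma,\e_\sigma>0$ such that
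\[
\nu_F\big(\C\setminus\DD(t,s)\big)\ge\e_\sigma
\]
for all $t\in\C$, all $s\le r_\sigma$, and all $F\in\cF_\sigma$ with $[F]=1$. For these $F$, Corollary \ref{jensen} gives $\|\omega_{G_{F,t}}\|\le C_\sigma\rho^{-1/m+\e_\sigma}$ when $\rho\le1$.

To control the dependence on $\sigma$, consider the definable function
\[
W(\sigma,r)=\sup\{N(G_{F,t}):F\in\cF_\sigma,\ [F]=1,\ \rho_F(t)=r\},\qquad 0<r\le1 .
\]
By Lemma \ref{growth}(ii) and \eqref{Lbound}, $W(\sigma,r)\le C_\sigma r^{-1/m+\e_\sigma/2}$. By (D2) there is an $\e_0>0$, independent of $\sigma$, such that $\sup_{r\le1}r^{1/m-2\e_0}W(\sigma,r)$ is finite for each $\sigma$. This supremum is monotone and definable in $\sigma$, so it is $O(\sigma^{-A})$ by (D1). Using Lemma \ref{growth}(ii) and \eqref{Lbound} once more, we get
\[
\|\omega_{G_{F,t}}\|\lesssim\sigma^{-A-1}\rho^{-1/m+\e_0},\qquad\rho\le1 .
\]
Take a geometric mean of this bound, with a small weight, and \eqref{nogain}. It gives an $\e=\e(\eta)\in(0,1/m)$ such that
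\begin{equation}\label{gain}
\|\omega_{G_{F,t}}\|\lesssim(1+H(P))\,\sigma^{-\eta/2}\rho^{-1/m+2\e},\qquad F\in\cF_\sigma,\ [F]=1,\ \rho\le1 .
\end{equation}

\subsubsection{Bounds for the period}
Let $F\in\cF_\sigma$. For real $t$ with $\rho>0$ put $\Psi(t)=I(G_{F,t})$. By Lemma \ref{period}, $\Psi$ extends holomorphically to $\DD(t,\rho)$ as a multiple of the period of $\omega$ over the flat extension of $\gamma_{G_{F,t}}$. Cauchy's estimate, (H2) and Lemma \ref{growth}(i) give
\[
|\Psi(t)|+\rho|\Psi'(t)|\lesssim L(G_{F,t})^C\sup_{|z-t|\le\rho/2}\|\omega_{G_{F,z}}\| .
\]
Write $M=(1+H(P))\sigma^{-\eta}$. From \eqref{nogain}, \eqref{Lbound} and \eqref{gain} we obtain
\begin{equation}\label{Psi}
|\Psi(t)|+\rho|\Psi'(t)|\lesssim
\begin{cases}M\rho^{-\kappa},&\rho\le1,\\ M\rho^{-1/(2m)},&\rho\ge1.\end{cases}
\end{equation}
Here we can always take $\kappa=1/2$, and we can take $\kappa=1/m-\e$ when $[F]=1$.

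\subsubsection{Fourier inversion}
Both sides of the inequality in Theorem \ref{osc} are continuous in $F$. By Sard's theorem we may therefore assume that all real critical points of $F$ are non-degenerate. This property is preserved by centering and rescaling, and it implies $|I(\la F)|\le C_F|\la|^{-d/2}$ for $|\la|\ge1$. The continuous function
\[
\phi(x_0)=I\big(G_{F,0}(x_0,\cdot)\big),
\]
which equals $|x_0|^nI(x_0^m\mathbf F)$ for $x_0\ne0$, is then $O(|x_0|^{-(m-2)d})$ at infinity. Thus it is integrable. Iterated integration and the substitution $\la=x_0^m$ give
\[
\Psi(t)=\int_\R e^{-itx_0^m}\phi(x_0)\,dx_0=\int_\R e^{-it\la}w(\la)\,d\la .
\]
Here $w\in L^1(\R)$, and for $\la>0$ we have, with nonzero constants $c,c'$,
\begin{equation}\label{w}
w(\la)=c\,\la^{k-1}I(\la\mathbf F)=c'\la^{1/m-1}\,\la^{2d/m}I(\la F)^2 .
\end{equation}
Since $w$ is continuous on $(0,\infty)$, Fourier inversion gives
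\[
w(\la)=\lim_{T\to\infty}\frac1{2\pi}\int e^{i\la t}\,\Psi(t)\chi(t/T)\,dt,\qquad\la>0,
\]
where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$.

Let $F\in\cF_\sigma$ and $\la\ge1$. Denote by $\rho_0(t)\le\rho(t)$ the distance from $t$ to the real parts of the critical values, of which there are at most $(m-1)^n$. The set $\rho_0<1/\la$ contributes $O(M\la^{\kappa-1})$ by \eqref{Psi}. Its complement consists of a bounded number of intervals, on which we integrate by parts once. By \eqref{Psi} the boundary terms and the integral of $|\Psi'|$ are $O(M\la^{\kappa})$, and the term with $\chi'$ tends to zero. Hence $|w(\la)|\lesssim M\la^{\kappa-1}$, and \eqref{w} becomes
\begin{equation}\label{final}
\la^{2d/m}|I(\la F)|^2\lesssim M\la^{\kappa-1/m},\qquad\la\ge1,\ F\in\cF_\sigma .
\end{equation}

Now let $F$ be as in the theorem, and take $\sigma=|\delta(P)|$. Centering does not change $|I(F)|$, so we assume that $F$ is centered. If $[F]\le1$, we use \eqref{final} with $\la=1$. Otherwise $F(\xi)=\la\tilde F(\la^{-1/m}\xi)$ with $\la=[F]$ and $[\tilde F]=1$. Then $I(F)=\la^{d/m}I(\la\tilde F)$, and we apply \eqref{final} to $\tilde F$ with $\kappa=1/m-\e$. \qed

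\subsection{A singular integral along polynomial curves}
The decay in $[F]$ is used through the following lemma.

\begin{lem}\label{hilbert}
Let $Q$ be a real nonsingular form. Let $F_\tau$, $\tau\in\R$, be real polynomials with leading form $Q$, whose coefficients are polynomials in $\tau$ of degree at most $l$. Then
\[
\sup_{T>1}\Big|\int_{1<|\tau|<T}I(F_\tau)\,\frac{d\tau}\tau\Big|\le C(Q,l).
\]
\end{lem}

\begin{proof}
Centering $F_\tau$ gives $I(F_\tau)=e^{ib(\tau)}\mathcal I(c(\tau))$. Here $b$ is a real polynomial, $c(\tau)=\sum_jc_j\tau^j$ is the vector of lower coefficients of $F_\tau^\circ$, and both have degree bounded in terms of $l$ and $m$. By Theorem \ref{osc} (after rescaling $Q$) and Section \ref{poly},
\[
|\mathcal I(c)|\lesssim(1+|c|)^{-\e},\qquad|\nabla\mathcal I(c)|\lesssim(1+|c|)^A .
\]
We may take $\e$ as small as we wish. Put $M=1+|c_0|$ and $\zeta(\tau)=\sum_{j\ge1}|c_j||\tau|^j$. Then $|c(\tau)-c_0|\le\zeta(\tau)$ and $\zeta(2\tau)\ge2\zeta(\tau)$. We divide the range of integration into three symmetric parts.

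Where $\zeta\le M^{-A}/2$, we replace $\mathcal I(c(\tau))$ by $\mathcal I(c_0)$. The error is at most $CM^A\int\zeta\,d\tau/|\tau|\lesssim1$. What remains is a bounded multiple of $\int_{1<|\tau|<r}e^{ib(\tau)}d\tau/\tau$. By the theorem of Stein and Wainger \cite{SW}, this is bounded in terms of the degree of $b$.

Where $M^{-A}/2<\zeta\le M/2$, we have $|\mathcal I(c(\tau))|\lesssim M^{-\e}$. This region meets $O(1+\log M)$ dyadic intervals, so its contribution is bounded.

Finally, consider the region $\zeta>M/2$. On a dyadic interval where $|\tau|\sim r$, some component of $c$ has supremum $\gtrsim\zeta(r)$, by equivalence of norms on polynomials of bounded degree. For small $\e$ the average of $|c|^{-\e}$ over that interval is therefore $\lesssim\zeta(r)^{-\e}$. These bounds form a convergent geometric series.
\end{proof}

\section{Proofs of Theorem \ref{disp} and Theorem \ref{main}}

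Throughout this section $F_1=\re F$, $F_2=\im F$, $P_1=\re P$ and $P_2=\im P$. For a real nonsingular form $Q$ put
\[
K(Q)=\sup\{|I(Q+R)|:R\text{ real},\ \deg R<m\}.
\]
By Theorem \ref{osc} and rescaling, $K(Q)$ is finite. If $\Phi$ is real with leading form $Q$, the kernel of $e^{i\Phi(D)}$ is $(2\pi)^{-d}I(\Phi+x\cdot\xi)$. By scaling and complex conjugation,
\begin{equation}\label{free}
\|e^{it\Phi(D)}\|_{1\to\infty}\le K(Q)\,|t|^{-d/m}.
\end{equation}

\subsection{Proof of Theorem \ref{disp}}
We prove a slightly more general statement. Call $P$ \emph{essentially real} if $P_1$ is nonsingular and there is a real matrix $g(\tau)$, polynomial in $\tau$, such that
\[
\det g(\tau)=1,\qquad(P_1+\tau P_2)\circ g(\tau)=P_1 .
\]
A real nonsingular form is essentially real, with $g$ the identity.

\begin{prop}\label{rough}
The conclusion of Theorem \ref{disp} holds for every essentially real $P$.
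\end{prop}

\begin{proof}
The first term is covered by \eqref{free}. For the second, we may assume $F_2\not\equiv0$. By scaling, and since $-P$ is also essentially real, we may take $t=1$. The symbol of $E_F(1)$ is $e^{iF_1}h(F_2)$, where $h(s)=e^{-s}\mathbf 1_{\{s>0\}}$. The functions
\[
h_T(s)=\frac1{2\pi}\int_{-T}^T\frac{e^{i\tau s}}{1+i\tau}\,d\tau
\]
are uniformly bounded and converge to $h(s)$ for $s\ne0$. Since $F_2\neq0$ almost everywhere, it suffices to bound the kernel of $e^{iF_1(D)}h_T(F_2(D))$ uniformly in $T$. This kernel is a constant multiple of
\[
\int_{-T}^TI(F_1+\tau F_2+x\cdot\xi)\,\frac{d\tau}{1+i\tau}=\int_{-T}^TI(F_\tau)\,\frac{d\tau}{1+i\tau},
\]
where $F_\tau=(F_1+\tau F_2+x\cdot\xi)\circ g(\tau)$. The polynomial $F_\tau$ has leading form $P_1$, and its degree in $\tau$ is bounded in terms of $P$. In particular $|I(F_\tau)|\le K(P_1)$. The function $(1+i\tau)^{-1}-(i\tau)^{-1}\mathbf 1_{\{|\tau|>1\}}$ is integrable, so Lemma \ref{hilbert} completes the proof.
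\end{proof}

\subsection{From dispersion to the Sobolev inequality}

\begin{prop}\label{reduction}
Let $2\le m<d$. Suppose that $F$ is a polynomial with $F_2\not\equiv0$, and that
\[
\|e^{itF_1(D)}\|_{1\to\infty}+\|E_F(t)\|_{1\to\infty}\le K|t|^{-d/m},\qquad t\ne0 .
\]
Then all the inequalities in Theorem \ref{main} hold for $u\in\cS(\R^d)$, with the constant $C(d,m,p)K^{m/d}$.
\end{prop}

\begin{proof}
Replacing $F$ by $K^{m/d}F$, we may assume $K=1$. Choose $\beta\in C_c^\infty((0,\infty))$ with $\sum_{j\in\Z}\beta(2^{-j}t)=1$ for $t>0$, and define
\[
T_j=-i\int_\R\beta(2^{-j}|t|)\sgn(t)\,E_F(t)\,dt .
\]
Let $\mu_j$ be the symbol of $T_j$. Where $F_2\neq 0$, it is the integral of $\mp i\beta(2^{-j}|t|)e^{itF}$ over the half-line $\pm t>0$ on which the exponential decays. Integration by parts shows that
\[
|\mu_j|\lesssim2^j(1+2^{2j}F_1^2)^{-1},
\]
and that $F\sum_{|j|\le J}\mu_j\to1$ boundedly and almost everywhere. Consequently $\sum_{|j|\le J}T_jF(D)u\to u$ uniformly for $u\in\cS$. It is enough to estimate these partial sums uniformly in $J$.

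The hypothesis gives
\begin{equation}\label{T1}
\|T_j\|_{1\to\infty}\lesssim2^{-j(d-m)/m}.
\end{equation}
The unitary group $e^{itF_1(D)}$ disperses at the rate $d/m>1$. So the Keel--Tao theorem \cite{KT} yields
\[
\|e^{itF_1(D)}f\|_{L^2_tL^r_x}\lesssim\|f\|_2,\qquad r=\frac{2d}{d-m}.
\]
Since $(1+2^{2j}F_1^2)^{-1}=\frac12\int e^{-|s|}e^{i2^jsF_1}ds$, the Cauchy--Schwarz inequality shows that this multiplier maps $L^2$ to $L^r$ with norm $\lesssim2^{-j/2}$. By Plancherel's theorem and duality,
\begin{equation}\label{T2}
\|T_j\|_{2\to r}+\|T_j\|_{r'\to2}\lesssim2^{j/2}.
\end{equation}

We now use Bourgain's summation argument \cite{Bo}, in the form stated in \cite[Section 3.1]{JKL}. Suppose $\|T_j\|_{p_0\to q_0}\lesssim2^{\e_0j}$ and $\|T_j\|_{p_1\to q_1}\lesssim2^{-\e_1j}$ with $\e_0,\e_1>0$. Then sums of the $T_j$ map $L^{p,1}$ to $L^{q,\infty}$, where
\[
\Big(\frac1p,\frac1q\Big)=\theta\Big(\frac1{p_0},\frac1{q_0}\Big)+(1-\theta)\Big(\frac1{p_1},\frac1{q_1}\Big),\qquad\theta=\frac{\e_1}{\e_0+\e_1}.
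\]
For \eqref{T2} and \eqref{T1} we have $\theta=2(d-m)/(2d-m)$. The two bounds in \eqref{T2} produce the points $B$ and $B'$, respectively. Real interpolation between them gives $L^p\to L^{q,p}\subset L^q$ on the open segment, which is the range \eqref{gap}, \eqref{range}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By density it is enough to consider $u\in\cS$. We may also assume $F_2\not\equiv0$, by adding $i\e$ to $F$ and letting $\e\to0$. For essentially real $P$, and in particular for real $P$, the theorem now follows from Propositions \ref{rough} and \ref{reduction}.

A general $P$ is treated by averaging over the real forms $P_\theta=\re(e^{-i\theta}P)$. The homogeneous polynomial $(a,b)\mapsto\delta(aP_1+bP_2)$ does not vanish at $(1,i)$. Hence $P_\theta$ is nonsingular for all but finitely many $\theta\in[0,2\pi]$.

\begin{lem}\label{dich}
Let $P$ be nonsingular. Then either $e^{-i\theta}P$ is essentially real for some $\theta$, or
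\begin{equation}\label{integrable}
\int_0^{2\pi}K(P_\theta)^{m/d}\,d\theta<\infty .
\end{equation}
\end{lem}

\begin{proof}
By rescaling we may assume $|P_\theta|\le1$ for all $\theta$. By Theorem \ref{osc}, the integrand is locally bounded where $P_\theta$ is nonsingular. Consider an angle at which $P_\theta$ is singular. After multiplying $P$ by a unimodular constant, this angle is $\pi/2$, and the singular form is $P_2$. Choose a real $\tau_0$ such that $Q=P_1+\tau_0P_2$ is nonsingular. For $\theta$ near $\pi/2$,
\[
P_\theta=c\,(P_2+zQ),\qquad|c|\sim1,\quad|z|\sim|\theta-\pi/2| .
\]
The function $\varphi(z)=-\log H(P_2+zQ)$ is subharmonic on $\C$. For $m\ge3$ this is Proposition \ref{subh} for the line $z\mapsto G_{P_2+zQ,1}$, and for $m=2$ it is clear. By \eqref{Hscale}, $\varphi(z)=\frac{2d}m\log|z|-\log H(Q)+o(1)$ at infinity. So $\nu=\Delta\varphi/2\pi$ has mass $2d/m$.

\smallskip
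\noindent\textit{The case where $\nu$ is not concentrated at $0$.}
Then $\nu$ has positive mass outside some disc centered at $0$. Hence $1+H(P_2+zQ)\lesssim|z|^{-2d/m+\e}$ for small $z$ and some $\e>0$. For $m\ge3$ this follows from Corollary \ref{jensen}. For $m=2$ it says that the determinant vanishes to order less than $d$. Also, $|\delta(P_2+zQ)|\gtrsim|z|^A$. Theorem \ref{osc} with a sufficiently small $\eta$ gives
\[
K(P_\theta)^{m/d}\lesssim|\theta-\pi/2|^{-1+\e'},\qquad\e'>0 .
\]
If this case occurs at every singular angle, then \eqref{integrable} holds.

\smallskip
\noindent\textit{The case where $\nu$ is concentrated at $0$.}
Now $\varphi-\frac{2d}m\log|z|$ is harmonic on $\C$ and has a limit at infinity, so it is constant. By \eqref{Hscale}, $H$ is constant on the nonsingular members of the line $Q_\tau=P_1+\tau P_2$, $\tau\in\C$. We show that $P$ is essentially real. We may assume $P_2\ne0$.

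If $m=2$, regard the forms as symmetric matrices. Then $\det(P_1+\tau P_2)$ is a nonzero constant, so $Z=P_1^{-1}P_2$ is nilpotent. The polynomial $g(\tau)=(1+\tau Z)^{-1/2}$ has the required properties.

Let $m\ge3$. By Proposition \ref{subh}, $P_2(\xi)+P_2(\xi')\in J_{G_{Q_\tau,1}}$ whenever $Q_\tau$ is nonsingular. Setting $\xi'=0$, $y=0$ and $x_0=0$, we find a matrix $Z(\tau)$ with
\[
P_2(\xi)=\big(Z(\tau)\xi\big)\cdot\nabla Q_\tau(\xi).
\]
It is unique, because the derivatives of $Q_\tau$ admit no relation with linear coefficients. Therefore $Z$ is holomorphic wherever $Q_\tau$ is nonsingular, and it is real for real $\tau$.

Solve $g'=-Zg$ near $\tau_0$ with $g(\tau_0)$ the identity. Differentiation shows that $Q_\tau\circ g(\tau)=Q$. By \eqref{Hscale}, $|\det g|=1$, and so $\det g=1$. Thus $\delta(Q_\tau)$ is constant near $\tau_0$, and hence for all $\tau$. Every $Q_\tau$ is then nonsingular. So we may take $\tau_0=0$, and $Z$ and $g$ are entire.

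The graph of $g$ lies in the algebraic set $\{(\tau,g):Q_\tau\circ g=P_1\}$. Its fibres over $\tau$ are finite, since the absence of linear relations means that the stabilizer of $P_1$ has trivial Lie algebra. So the entries of $g$ are entire algebraic functions, that is, polynomials.
\end{proof}

Multiplication of $F$ by a unimodular constant does not affect the theorem. It remains to treat the case \eqref{integrable}. For $z\in\C$ and $\e>0$ we have the identity
\[
\frac1{2\pi}\int_0^{2\pi}\frac{e^{-i\theta}z}{\re(e^{-i\theta}z)+i\e}\,d\theta=1-\frac{\e}{\sqrt{|z|^2+\e^2}} .
\]
Indeed, by rotation we may take $z=r\ge0$, and $\frac1{2\pi}\int_0^{2\pi}(r\cos\theta+i\e)^{-1}d\theta=-i(r^2+\e^2)^{-1/2}$.

Put $f=F(D)u$ and $F_\theta=\re(e^{-i\theta}F)$. Since $F\ne0$ almost everywhere, the identity gives
\[
u=\lim_{\e\to0}\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}\big(F_\theta(D)+i\e\big)^{-1}f\,d\theta
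\]
uniformly on $\R^d$. By \eqref{free}, the polynomial $F_\theta+i\e$ satisfies the hypothesis of Proposition \ref{reduction} with $K=2K(P_\theta)$. Applying that proposition to the Schwartz function $(F_\theta(D)+i\e)^{-1}f$, and then Minkowski's inequality and Fatou's lemma, we obtain
\[
\|u\|_q\lesssim\|f\|_p\int_0^{2\pi}K(P_\theta)^{m/d}\,d\theta .
\]
The endpoint bounds follow in the same way, because $L^{q,\infty}$ is normable. This proves Theorem \ref{main}. \qed

\subsection{Failure for a singular principal symbol}\label{nec}
Let $P(\xi)=|\xi|^4$ and $F_\e(\xi)=(|\xi|^2-1)^2+\e^2$. Fix $f\in\cS(\R^d)$ with $\widehat f=1$ near the unit sphere, and put $u_\e=F_\e(D)^{-1}f\in\cS$. Then
\[
\|u_\e\|_q\|f\|_{q'}\ge\int u_\e\bar f\,dx=(2\pi)^{-d}\int\frac{|\widehat f(\xi)|^2}{(|\xi|^2-1)^2+\e^2}\,d\xi\gtrsim\frac1\e .
\]
Since $F_\e(D)u_\e=f$ does not depend on $\e$, the uniform inequality \eqref{Sob} fails for every pair $p,q$.

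\section{Application to unique continuation}

Conjugation by $e^{v\cdot x}$ turns $F(D)$ into $F(D+iv)$, which has the same leading form. Thus Theorem \ref{main} contains the following Carleman estimate.

\begin{cor}\label{carleman}
Let $P,p,q$ be as in Theorem \ref{main}, with \eqref{gap} and \eqref{range}. Then
\[
\|e^{v\cdot x}u\|_q\le C\|e^{v\cdot x}F(D)u\|_p
\]
whenever $v\in\R^d$ and $e^{v\cdot x}u\in W^{m,p}(\R^d)$. The constant depends only on $P$ and $p$.
\end{cor}

The argument of \cite{KRS} now gives unique continuation for potentials in the scale-invariant class. The hyperplanes which occur are allowed to be characteristic.

\begin{cor}
Let $P$ and $p$ be as in Corollary \ref{carleman}.

{\rm(i)} Suppose that $V\in L^{d/m}(\R^d)$, $u\in W^{m,p}(\R^d)$ and $|F(D)u|\le|Vu|$ almost everywhere. If $u$ vanishes on a half-space, then $u=0$.

{\rm(ii)} Suppose that $V\in L^{d/m}_{loc}$, $u\in W^{m,p}_{loc}$ and $|F(D)u|\le|Vu|$ near a point $x_*$. If, near $x_*$, the support of $u$ lies in a closed ball with $x_*$ on its boundary, then $u$ vanishes near $x_*$.
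\end{cor}

\begin{proof}
(i) After a translation, $u$ is supported in $\{x\cdot e\ge0\}$ for a unit vector $e$. Choose $h>0$ such that $C\|V\|_{L^{d/m}(\Pi)}\le1/2$ for every slab $\Pi$ of width $h$. For $\la>0$, Corollary \ref{carleman} and H\"older's inequality give
\[
\|e^{-\la x\cdot e}u\|_q\le\tfrac12\|e^{-\la x\cdot e}u\|_q+Ce^{-\la h}\|V\|_{d/m}\|u\|_q .
\]
These norms are finite by the Sobolev embedding. Letting $\la\to\infty$ shows that $u=0$ for $x\cdot e<h$, and we repeat the step.

(ii) Take $x_*=0$ and let $e$ be the inner normal of the ball there. Let $\chi$ be a cutoff which equals $1$ near $0$ and satisfies $C\|V\|_{L^{d/m}(\operatorname{supp}\chi)}\le1/2$. The function $[F(D),\chi]u\in L^p$ is supported in $\{x\cdot e\ge h\}$ for some $h>0$. As before, $\|e^{-\la x\cdot e}\chi u\|_q\lesssim e^{-\la h}$, so $\chi u=0$ for $x\cdot e<h$.
\end{proof}

Theorem \ref{disp} also gives a uniform inequality for evolution operators, with no restriction on the order. It extends that of Kenig and Sogge \cite{KS} for the Schr\"odinger operator. For higher order Carleman estimates of this kind in one space variable, see \cite{HHZ}.

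\begin{prop}
Let $d,m\ge2$, let $P$ be a real nonsingular form, and let $q=2(d+m)/d$. Then
\[
\|u\|_{L^q(\R^{1+d})}\le C(P)\,\|(\partial_t-iF(D_x))u\|_{L^{q'}(\R^{1+d})},\qquad u\in\cS(\R^{1+d}),
\]
for all complex lower order terms $R$.
\end{prop}

\begin{proof}
We may assume $F_2\not\equiv0$. With $f=(\partial_t-iF(D_x))u$, the Fourier transform in $x$ gives
\[
u(t)=\int\sgn(t-s)\,E_F(t-s)f(s)\,ds .
\]
Interpolating Theorem \ref{disp} with $\|E_F(t)\|_{2\to2}\le1$, we get $\|E_F(t)\|_{q'\to q}\lesssim|t|^{-2/q}$. The Hardy--Littlewood--Sobolev inequality in $t$ finishes the proof.
\end{proof}

\end{document}
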